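\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\st}[2]{\langle #1\rangle_{#2}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\head}[1]{\bigskip\begin{center}{\bf #1}\end{center}}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{The Izergin--Korepin determinant at all roots of unity\\
and a Razumov--Stroganov correspondence in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the state sum of the inhomogeneous six-vertex model with domain wall
boundary, allowing higher spins on the lines. Stroganov found that for spin $1/2$
and a third root of unity it is symmetric in the union of the horizontal and
vertical spectral parameters. Fonseca and Balogh extended this to equal spins
$\ell/2$ and a root of order $2\ell+1$. We show that at a root of unity of any
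order $N$, and for all spins at which it does not vanish, the state sum is an
explicit factor times a staircase Schur function. A row of spin $\ell/2$ and a
column of spin $(N-1-\ell)/2$ enter this function in the same way. The range is
exact: for spins $\ell/2$ and $k/2$ on a lattice of size at least $3\times3$, a
nontrivial symmetry in the union exists if and only if $N=\ell+k+1$. The case
$\ell=1$ gives a product formula for a weighted enumeration of rectangular
alternating sign matrices. This interprets the numbers found by Di~Francesco and
Zinn-Justin in the ground state of the $A_{N-2}$ model. Finally we prove that the
whole ground state is a sum over these matrices, which is a Razumov--Stroganov
correspondence for every $sl_{N-1}$.
\end{abstract}

\head{1. Higher spin models with domain wall boundary and the Izergin--Korepin
determinant}

Fix a crossing parameter $\eta$ with $\sin\eta\ne0$, and put
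\[
q=e^{i\eta},\qquad [u]=\frac{\sin\eta u}{\sin\eta},\qquad [k]!=[1][2]\cdots[k].
\]
We shall repeatedly use the identity
\begin{equation}\label{id}
[a][b+1]-[a+1][b]=[a-b].
\end{equation}

Take a lattice with $n$ rows and $m$ columns, and positive integers
$k_1,\dots,k_m$ with sum $n$. A horizontal edge has a state in $\{0,1\}$. A
vertical edge of column $j$ has a state in $\{0,\dots,k_j\}$, and we say that this
column has spin $k_j/2$. The states $h,h',s,s'$ of the left, right, upper and lower
edges at a vertex must satisfy $s+h=s'+h'$. The \emph{domain wall boundary} has
states $1$ on the left, $0$ on the right, $0$ at the top and $k_j$ at the bottom.

The rows carry parameters $u_i$ and the columns carry parameters $v_j$. A vertex
with parameters $u,v$ in a column of spin $k/2$ has the following weight:
\begin{equation}\label{weights}
\begin{array}{c|cccc}
(h,h')&(1,1)&(0,0)&(1,0)&(0,1)\\ \hline
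\text{weight}&[u-v+s-\frac k2]&[u-v-s+\frac k2]&[k-s]&[s]
\end{array}
\end{equation}
If all $k_j=1$, this is the six-vertex model of \cite{St}. Let $Z$ be the sum, over
all configurations, of the product of the vertex weights. Column $j$ makes every
step $s\to s+1$ at least once, so $Z=0$ if $[k_j]!=0$. We therefore assume that
$[k_j]!\ne0$ for all $j$. In the variables $x_i=e^{2i\eta u_i}$ and
$y_j=e^{2i\eta v_j}$, the normalized state sum is
\begin{equation}\label{norm}
\cZ=\frac{(q-q^{-1})^{n(m-1)}}{\prod_j[k_j]!}
\prod_i x_i^{(m-1)/2}\prod_j y_j^{(n-k_j)/2}\;Z .
\end{equation}

For lists $U,V$ write $R(U,V)=\prod_{a\in U,\,b\in V}(a-b)$, and let $\Delta(U)$ be
the Vandermonde product. A sign $\pm$ never depends on the spectral parameters. Put
$X=\{x_1,\dots,x_n\}$. When all $k_j=1$ and $Y=\{y_1,\dots,y_n\}$, the formula of
Izergin and Korepin \cite{Iz,Ko} reads
\begin{equation}\label{IK}
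\cZ=\pm\frac{R(X,qY)R(X,q^{-1}Y)}{\Delta(X)\Delta(Y)}\det M,\qquad
M_{x,y}=\frac1{(x-qy)(x-q^{-1}y)} .
\end{equation}

Higher spins reduce to this case by fusion \cite{KRS,CFK}. We recall the argument
in order to fix the constants. Put a column of spin $k/2$ with parameter $v+1/2$
just to the left of a column of spin $1/2$ with parameter $v-k/2$. In one row, fix
their upper states $s,\sigma$ and the outer horizontal states $h,h'$, and sum over
the middle edge. With $p=u-v+(k-1)/2$ the results are
\[
\begin{array}{c|cc}
(h,h')&\sigma=0&\sigma=1\\ \hline
(1,1)&[p+s-k][p]&[p+s-k][p+1]+[k-s]\\
(0,0)&[p-s][p+1]+[s]&[p-s][p]\\
(1,0)&[k-s][p+1]+[p+s-k]&[k-s][p]\\
(0,1)&[s][p]&[s][p+1]+[p-s]
\end{array}
\]
By \eqref{id}, each entry is $[p]$ times the weight \eqref{weights} for spin
$(k+1)/2$, parameter $v$ and upper state $s+\sigma$. Define the \emph{string}
\[
\st yr=\{q^{r-1}y,\ q^{r-3}y,\ \dots,\ q^{1-r}y\}.
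\]
By induction, $k$ columns of spin $1/2$ with parameters $\st yk$ act as one column
of spin $k/2$, with the extra factor
$\prod_{w\in\st y{k-1}}(x-w)/((q-q^{-1})\sqrt{xw})$ in each row.

From now on let $Y=\bigcup_j\st{y_j}{k_j}$ and
$Y^\pm=\bigcup_j\st{y_j}{k_j\pm1}$, all unions being taken with multiplicities.
Since $qY\cup q^{-1}Y=Y^+\cup Y^-$, and the extra factors cancel $R(X,Y^-)$,
formula \eqref{IK} gives
\begin{equation}\label{fused}
\cZ\prod_j[k_j]!=\pm\frac{R(X,Y^+)}{\Delta(X)\Delta(Y)}\det M .
\end{equation}

In the same way, a \emph{row of spin $\ell/2$} with parameter $x$ means $\ell$ rows
whose parameters form the string $\st x\ell$. Up to normalization, this is the
higher spin model of \cite{CFK,FB}.

\head{2. The basic formula for the state sum}

Stroganov \cite{St} obtained a linear functional equation for the spin $1/2$ state
sum at every root of unity, and solved it at a third root. His solution is a Schur
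function, as also found by Okada \cite{Ok}. We shall find the state sum at every
root of unity. The first step, valid for all $q$, replaces $\det M$ by an
$m\times m$ determinant of sums of residues. Formulas of this kind are familiar
from separation of variables; compare \cite{KKN}.

Let the $x_i$ and $y_j$ be generic. Write $P_U(z)=\prod_{a\in U}(z-a)$, and let
$\chi_j$ be the indicator function of $Y_j^+=\st{y_j}{k_j+1}$. Let $T$ be the
determinant of the values of the $n+m$ functions $1/(z-x_i)$ and $\chi_j(z)$ at the
$n+m$ points of $Y^+$. We have
\[
\frac1{q^{-1}y-x}-\frac1{qy-x}=(q-q^{-1})\,y\,M_{x,y}.
\]
Taking differences of neighbouring points in each string therefore gives
\[
T=\pm(q-q^{-1})^n\prod_j y_j^{k_j}\,\det M .
\]

On the other hand, multiply all the functions by $P_X(z)$. This gives
$R(X,Y^+)\,T=\pm\Delta(X)\,T'$, where $T'$ is the determinant of the values of
\[
1,\ z,\ \dots,\ z^{n-1},\ P_X\chi_1,\ \dots,\ P_X\chi_m .
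\]
Replace the values of a function $\varphi$ by the sums
$\sum_{z\in Y^+}z^b\varphi(z)/P'_{Y^+}(z)$, where $0\le b<n+m$. This change has
determinant $\pm1/\Delta(Y^+)$. For $\varphi=z^a$ the sum is $0$ if $a+b<n+m-1$,
and is $1$ if $a+b=n+m-1$. The new matrix is thus block triangular, and
\[
T'=\pm\Delta(Y^+)\,D,\qquad
D=\det_{1\le j\le m,\ 0\le b<m}\ \sum_{z\in Y_j^+}\frac{z^bP_X(z)}{P'_{Y^+}(z)} .
\]

For $r\ge0$ put $\Pi_r(y,y')=\prod_{w\in\st{y'}r}(y-w)$ and $\Pi_{-r}=1/\Pi_r$.
Cancelling common factors, within one string and between two strings, gives
\[
\frac{\Delta(Y^+)}{\Delta(Y)}=\pm(q-q^{-1})^n\prod_j y_j^{k_j}[k_j]!
\prod_{j<j'}\Pi_{k_j+k_{j'}+1}(y_j,y_{j'}).
\]
Substituting into \eqref{fused}, we obtain
\begin{equation}\label{generic}
\cZ=\pm D\prod_{j<j'}\Pi_{k_j+k_{j'}+1}(y_j,y_{j'}).
\end{equation}

Now let $q^2$ be a primitive $N$-th root of unity. Put $d=N-1$, so that our
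assumption becomes $k_j\le d$. The points of $Y_j^+$ are distinct roots of
$z^N=\omega_j$, where $\omega_j=(q^{k_j}y_j)^N$. The remaining roots form the
string $\st{q^Ny_j}{d-k_j}$. The list
\[
U=X\cup\bigcup_j\st{q^Ny_j}{d-k_j}
\]
has $dm$ elements, and
\[
\frac{P_X(z)}{P_{Y^+}(z)}=\frac{P_U(z)}{\prod_j(z^N-\omega_j)} .
\]
As $P_U$ vanishes at the remaining roots, the $(j,b)$ entry of $D$ equals
\[
\frac1{\prod_{j'\ne j}(\omega_j-\omega_{j'})}\cdot
\frac1N\sum_{z^N=\omega_j}z^{b+1-N}P_U(z)
=\frac{\sum_{a=0}^{m-1}\omega_j^a\,c_{ab}}
{\prod_{j'\ne j}(\omega_j-\omega_{j'})},
\]
where $c_{ab}$ is the coefficient of $z^{Na+N-1-b}$ in $P_U$. Hence
\[
D=\pm\frac{\det(c_{ab})}{\prod_{j<j'}(\omega_j-\omega_{j'})} .
\]
In terms of elementary symmetric functions,
$\det(c_{ab})=\pm\det\big(e_{d(m-i)-i+j}(U)\big)_{i,j=1}^m$. By the dual
Jacobi--Trudi formula this is $\pm s_\lambda(U)$, where $\lambda$ is the staircase
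in which each of the parts $m-1,m-2,\dots,1,0$ occurs $d$ times.

It remains to simplify the prefactor. Put $K=k_j+k_{j'}+1$. The product of the
factors $y_j-q^{1-K+2r}y_{j'}$ over $0\le r<K$ is $\Pi_K(y_j,y_{j'})$, and over
$0\le r<N$ it is $\pm(\omega_j-\omega_{j'})$. The quotient is
$\Pi_{K-N}(y_j,q^Ny_{j'})$. We have proved the following.

\begin{theorem}
Let $q^2$ have order $N\ge2$ and let $1\le k_j\le N-1$. Then
\begin{equation}\label{main}
\cZ=\pm\,s_\lambda\Big(X\cup\bigcup_j\st{q^Ny_j}{N-1-k_j}\Big)
\prod_{j<j'}\Pi_{k_j+k_{j'}+1-N}(y_j,q^Ny_{j'}).
\end{equation}
\end{theorem}

With all $k_j=1$, this evaluates the Izergin--Korepin determinant itself at every
root of unity.

\head{3. The symmetry in the spectral parameters and its exact range}

Give a row of spin $\ell/2$ the position $x$ and the charge $\ell$. Give a column
of spin $k/2$ the position $q^Ny$ and the charge $N-1-k$. The Schur function in
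\eqref{main} depends only on the unordered list of the pairs (position, charge). In
particular, if all charges lie between $1$ and $N-2$, any $m$ of the lines may be
taken as the columns, and only the explicit prefactor changes.

Suppose that all rows have spin $\ell/2$, all columns have spin $k/2$, and
$N=\ell+k+1$. Then all charges are equal, and we conclude that

\medskip\noindent
{\bf the function \boldmath$\cZ/\prod_{j<j'}\Pi_{k-\ell}(y_j,q^Ny_{j'})$ is
symmetric in the union $\{x_i\}\cup\{q^Ny_j\}$.}
\medskip

For $\ell=k=1$ and $\eta=2\pi/3$ this is Stroganov's theorem. For $\ell=k$ and
$\eta=2\pi/(2\ell+1)$ it is the symmetry found by Fonseca and Balogh \cite{FB}.
They identified $\cZ$ with a Macdonald polynomial, which by \eqref{main} is a
specialized Schur function.

We now show that there are no other cases, even if arbitrary prefactors are
allowed. Formula \eqref{IK} is unchanged up to sign when $X$ and $Y$ are
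interchanged, so we take $\ell\le k$. Let there be $m\ge3$ columns and $m'=mk/\ell$
rows. If $N=k+1$, then \eqref{main} is a function of the $x_i$ times a function of
the $y_j$, and the question is empty. So we assume that $[k+1]!\ne0$. Suppose that
\begin{equation}\label{hyp}
f(x_1,\dots,x_{m'})\,g(y_1,\dots,y_m)\,\cZ=S(x_1,\dots,x_{m'},cy_1,\dots,cy_m),
\end{equation}
where $f,g,S$ are nonzero rational functions, $S$ is symmetric, and $c\ne0$.

First let $q^2$ have finite order $N=d+1$, and put $w=d-k\ge1$. We must show that
$w=\ell$. Let $G$ be the Schur function in \eqref{main}, and put
$\Lambda(r)=\lambda_1+\dots+\lambda_r$. We claim that the total degree of $G$ in
$x_1,\dots,x_a,y_1,\dots,y_b$ is exactly $\Lambda(a\ell+bw)$.

This is an upper bound, since $\lambda$ dominates every exponent occurring in
$s_\lambda$. To see that it is attained, order the lines with these $a+b$ first,
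and cut $\lambda$ into consecutive blocks $\mu$ whose lengths are the charges. The
monomial in the positions with exponents $|\mu|$ has the required degree. Its
coefficient is the product over the blocks of
\[
s_\mu(\st1r)=\prod_{1\le i<j\le r}\frac{[\mu_i-\mu_j+j-i]}{[j-i]},
\]
where $r\le d$ is the length of $\mu$. Within a block $\mu_i-\mu_j\le1$, so every
argument lies between $1$ and $d$. The coefficient is therefore nonzero.

The degree of a rational function in a set of variables is that of its numerator
minus that of its denominator, and it is additive under products. So \eqref{hyp}
shows that $\Lambda(a\ell+bw)$ is a function of $a$, plus a function of $b$, plus a
function of $a+b$. Put
\[
\delta(r)=\Lambda(r+\ell)+\Lambda(r+w)-\Lambda(r)-\Lambda(r+\ell+w).
\]
It follows that, for $0\le a<m'$ and $0\le b<m$, the number $\delta(a\ell+bw)$
depends only on $a+b$. Write $t_+=\max(t,0)$. From
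$\Lambda(r)=(m-1)r-\sum_{p\ge1}(r-pd)_+$ and $\ell+w\le d$ we find
\[
\delta(r)=\min(d-r,\ \ell,\ w,\ r+\ell-k)_+\qquad(0\le r\le d).
\]
Write $k=a\ell+\nu$ with $0\le\nu<\ell$. Then $a\ge1$ and $m'\ge3a\ge a+2$. If
$w\ne\ell$, each of the following cases gives a contradiction.
\begin{itemize}
\item If $\nu>0$, the pairs $(a,0)$ and $(a-1,1)$ give $\min(w,\ell-\nu)$ and
$\min(\ell,w-\nu)_+$. The first is smaller when $\ell<w$ and larger when $\ell>w$.
\item If $\nu=0$ and $\ell<w$, the pair $(a,1)$ gives $\delta(d)=0$, while
$(a+1,0)$ gives $\delta(k+\ell)>0$.
\item If $\nu=0$ and $\ell>w$, the pair $(a,1)$ gives $0$, while $(a-1,2)$ gives
$\delta(d+w-\ell)>0$.
\end{itemize}
Hence $N=\ell+k+1$.

Now suppose that $q$ is not a root of unity. Write $f$, $g$ and $S$ as ratios of
polynomials, symmetric ones in the case of $S$. Consider the ring generated by $q$,
$c$, the nonzero coefficients of these polynomials, the numbers $q^{2r}-1$ for
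$1\le r\le\ell+k+1$, and the inverses of all of these. It is finitely generated, so
its quotient by a maximal ideal is a finite field. With $\cZ$ given by
\eqref{generic}, the identity \eqref{hyp} descends to this field, and $f,g,S$
remain nonzero. There $q^2$ has a finite order $N>\ell+k+1$. The passage from
\eqref{generic} to \eqref{main} and the computation of degrees are valid over any
field in which $q^2$ has order $N$. They give $N=\ell+k+1$, a contradiction. We
arrive at the following classification.

\begin{theorem}
Let the rows have spin $\ell/2$ and the $m\ge3$ columns have spin $k/2$, where
$1\le\ell\le k$ and $[k+1]!\ne0$. The state sum is symmetric in the union of the
spectral parameters, in the sense of \eqref{hyp}, if and only if $q^2$ is a root of
unity of order exactly $\ell+k+1$.
\end{theorem}

\head{4. An ASM theorem for every root of unity}

In the rest of the paper
\[
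\eta=\pi/N,\qquad d=N-1\ge2,\qquad k_j=d-1,\qquad n=(d-1)m,
\]
and the rows have spin $1/2$. All charges are then $1$. Note that $[N-r]=[r]$, so
$[d]=1$ and $[d+1]=0$.

The Schur function $s_\lambda$ in $dm$ free variables was met by Di~Francesco and
Zinn-Justin \cite{DZ} as the weighted sum of the components of the ground state of
the $A_{d-1}$ model. They recorded its value
\[
s_\lambda(1,\dots,1)=N^{m(m-1)/2}A_m^{(d)},\qquad
A_m^{(d)}=\frac{\prod_{i=1}^{d-1}\prod_{j=0}^{m-1}(Nj+i)!}
{\prod_{j=0}^{m(d-1)-1}(m+j)!} .
\]
The numbers $A^{(2)}_m=1,2,7,42,\dots$ count alternating sign matrices (ASMs)
\cite{Ze,Ku}. The next sequence is $A^{(3)}_m=1,5,90,\dots$. The authors of
\cite{DZ} asked for an interpretation of $A_m^{(d)}$, possibly as a domain wall
partition function. Theorem~1 provides one.

Write $s'-s$ at each vertex. This identifies the configurations with the set
$\mathcal A$ of $n\times m$ matrices $B$ with entries $0,\pm1$ such that
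\begin{itemize}
\item in each row the nonzero entries alternate, beginning and ending with $1$;
\item the partial column sums $s_{ij}=B_{1j}+\dots+B_{ij}$ lie in
$\{0,\dots,d-1\}$, and each full column sum is $d-1$.
\end{itemize}
These are rectangular relatives of the higher spin ASMs of \cite{BK}.

Take $u_i=N/2$ and $v_j=0$. The four weights \eqref{weights} become
$[s+1]$, $[s+1]$, $[s+2]$, $[s]$, which is $[s'+1]$ in every case. So $Z$ is the
sum of the positive numbers
\[
\wt(B)=\prod_{i,j}[s_{ij}+1].
\]
Here $x_i=q^Ny_j=-1$. Put $\kappa=2\sin\eta$. From $\prod_{p=1}^{d}|1-q^{2p}|=N$ we
get
\[
[d-1]!=[d]!=N/\kappa^d,\qquad |\Pi_{N-3}(1,-1)|=N/\kappa^2 .
\]
Taking absolute values in \eqref{norm} and \eqref{main} gives
\[
Z=([d]!)^m\,\kappa^{-n(m-1)}\,(N/\kappa^2)^{m(m-1)/2}\,N^{m(m-1)/2}A_m^{(d)} ,
\]
which simplifies as follows.

\begin{theorem}
For all $d\ge2$ and $m\ge1$,
\[
\sum_{B\in\mathcal A}\wt(B)=([d]!)^{m^2}A_m^{(d)} .
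\]
\end{theorem}

For $d=2$ all weights are $1$, and this is the ASM theorem. For $d=3$ each partial
column sum equal to $1$ contributes a factor $\sqrt2$. For example, for $m=2$ the
six matrices have weights $2,2,4,4,4,4$, with sum $2^2\cdot5$.

\head{5. The Razumov--Stroganov correspondence in higher rank}

For $d=2$, Razumov and Stroganov \cite{RS} conjectured that each component of the
ground state counts a class of ASMs. Cantini and Sportiello proved this
\cite{CS1,CS2}. We extend their theorem to every $d$, following the plan of
\cite{CS2}, which rests on Wieland's gyration \cite{Wi}. Two new ingredients are
needed: a pair of $sl_d$ webs attached to each matrix, and a linear identity that
replaces the gyration bijection. Let $m\ge2$ and $L=n+m=dm$.

\medskip\noindent{\it Webs.}
A web is an oriented plane graph in a disc whose edges have labels in
$\{0,\dots,d\}$. An inner vertex is either a \emph{merge}, with one outgoing edge
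whose label is the sum of the incoming labels, or a \emph{split}, which is the
reverse. Edges labelled $d$ may begin or end freely inside the disc. There are $L$
\emph{legs}: edges labelled $1$ that enter radially at equidistant boundary points,
numbered clockwise.

A web defines a vector in $(\mathbb C^d)^{\otimes L}$ by the rule of \cite{MOY},
which we state in the form of \cite{Ro}. Colour each edge labelled $a$ by an
$a$-element subset of $\{1,\dots,d\}$, taking disjoint unions at the vertices. For
each pair $\gamma<\gamma'$, the edges containing exactly one of the two colours form
disjoint curves. Orient them along the edges containing $\gamma$ and against those
containing $\gamma'$. A curve with total turning angle $\theta$ has weight
$q^{\theta/2\pi}$. A component of the vector is the sum, over the colourings with
given colours on the legs, of the product of these weights.

We identify a web with its vector, and count it as zero if a label leaves
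$\{0,\dots,d\}$. On two parallel strands directed downwards, let $F$ be a rung
labelled $1$ from left to right, and $E$ such a rung from right to left. In a
product the right factor is the upper one. We use the following standard rules
\cite{MOY,Ro,CKM}.
\begin{itemize}
\item[(i)] A web is unchanged by isotopy, by regrouping consecutive merges or
consecutive splits, by erasing edges labelled $0$ or $d$, and by reversing an edge
while changing its label from $a$ to $d-a$.
\item[(ii)] Splitting an edge labelled $r$ into $r$ edges labelled $1$ and merging
them again multiplies a web by $[r]!$.
\item[(iii)] On strands labelled $a$ (left) and $b$ (right), $EF-FE=[a-b]$.
\end{itemize}

Let $e_i$ attach a merge followed by a split to the legs $i$ and $i+1$, with
indices modulo $L$. Thus $e_i=EF=FE$ on these legs, and $e_i^2=[2]e_i$. Let $\rho$
be the rotation that raises the number of each leg by one, so that
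$\rho e_i\rho^{-1}=e_{i+1}$. The span of the webs is the Hecke algebra module of
rectangular shape on which the model of \cite{DZ} is defined. In their path basis
the $e_i$ have nonnegative entries and a common positive left eigenvector with
eigenvalue $[2]$. The ground state is the Perron--Frobenius vector of $\sum_ie_i$,
that is, the solution of
\begin{equation}\label{ground}
\sum_{i=1}^L\big([2]-e_i\big)\Psi=0 .
\end{equation}
We shall verify \eqref{ground} directly, without using that basis.

\medskip\noindent{\it A positive functional.}
Give a vertex at which $a_1,a_2,\dots$ merge into $a$, or are split from $a$, the
factor $\sqrt{[a]!/([a_1]!\,[a_2]!\cdots)}$. Let $\epsilon(W)>0$ be the product of
these factors over the vertices of $W$. Since $[a]!\,[d-a]!=[d]!$, the factor of a
trivalent vertex is symmetric in $a_1$, $a_2$ and $d-a$, and it is $1$ when one of
these is $0$. Hence $\epsilon$ obeys (i), and it clearly obeys (ii). Moreover
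\[
\epsilon(EF)=[a][b+1],\qquad \epsilon(FE)=[a+1][b].
\]
These expressions vanish when a label leaves its range, because $[0]=[d+1]=0$. So
$\epsilon$ obeys (iii) by \eqref{id}.

It follows that the value of a closed web equals its $\epsilon$. Indeed, by (i) and
(ii) a closed web is a multiple of a ladder \cite[Section~5]{CKM}, that is, of a
word in rungs $E_c,F_c$ on parallel strands which begin and end with the labels
$(d,\dots,d,0,\dots,0)$. Each $E_c$ annihilates these labels, and commutes with
$F_{c'}$ for $c'\ne c$ by (i). So the word is evaluated by moving every $E_c$ to
the top with (iii), and this computation is the same for the value and for
$\epsilon$. Closing all webs with one fixed web outside the disc now shows that
$\epsilon$ is a linear functional on their span.

\medskip\noindent{\it The two webs of a matrix.}
Declare the lattice vertices to be merges and splits in a checkerboard pattern.
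There are two such patterns, $+$ and $-$. For $B\in\mathcal A$ define $W_\pm(B)$ as
follows.
\begin{itemize}
\item A vertical edge with state $s$ points down. Its label is $s+1$ if it leaves a
merge or enters a split, and $s$ otherwise.
\item A horizontal edge with state $h$ points away from a split and towards a
merge. Its label is $h$ if it points right, and $1-h$ if it points left.
\end{itemize}
The relation $s+h=s'+h'$ makes the labels add up correctly at both kinds of vertex.
An external edge at the bottom with label $d-1$ is read, by (i), as an incoming
edge labelled $1$. The $2L$ external edges are then alternately legs and edges
labelled $0$ or $d$, and the two patterns have complementary sets of legs. For
$d=2$, the edges labelled $1$ in $W_+$ and in $W_-$ form the two complementary
fully packed loop configurations of the ASM.

A lattice vertex has the factor $\sqrt{[s'+1]!/[s]!}$ as a merge and
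$\sqrt{[s+1]!/[s']!}$ as a split. The product is $\sqrt{[s+1][s'+1]}$, so
\begin{equation}\label{twowebs}
\epsilon(W_+(B))\,\epsilon(W_-(B))=\wt(B).
\end{equation}
Our candidates for the ground state are
\[
\Psi_\pm=\sum_{B\in\mathcal A}\epsilon(W_\mp(B))\,W_\pm(B).
\]

\medskip\noindent{\it Gyration.}
Divide the faces of the lattice, including those on the boundary, into the two
checkerboard classes, and choose one class. Each edge borders one chosen face. Each
vertex touches two, a higher and a lower one. Regroup the vertex into two vertices
joined by a \emph{link} from the higher face to the lower one. In both patterns the
link has the same label. It is $s+h=s'+h'$ if the higher face is on the left, and
$s+1-h'=s'+1-h$ if it is on the right. Once the labels of all links are fixed, the
states around different chosen faces are independent, so we can compare $\Psi_+$
with $\Psi_-$ face by face.

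Consider an inner face with incoming links $a,b$, and let $h,\bar h$ be the states
of its upper and lower edges. Figure~1 shows its two webs. In case I the upper left
corner is a split, and in case II it is a merge.

\begin{center}
\begin{picture}(360,125)
\put(50,120){\vector(0,-1){90}}\put(110,120){\vector(0,-1){90}}
\put(39,110){$a$}\put(115,110){$b$}
\put(50,95){\vector(1,0){60}}\put(77,99){$h$}
\put(110,55){\vector(-1,0){60}}\put(66,41){$1-\bar h$}
\put(18,72){$a-h$}\put(115,72){$b+h$}\put(78,15){I}
\put(240,120){\vector(0,-1){90}}\put(300,120){\vector(0,-1){90}}
\put(229,110){$a$}\put(305,110){$b$}
\put(300,95){\vector(-1,0){60}}\put(256,99){$1-h$}
\put(240,55){\vector(1,0){60}}\put(267,41){$\bar h$}
\put(187,72){$a+1-h$}\put(305,72){$b-1+h$}\put(265,15){II}
\put(155,0){Figure 1}
\end{picture}
\end{center}

The two webs are $E^{1-\bar h}F^h$ and $F^{\bar h}E^{1-h}$, and they have the same
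outgoing links. Multiplying each by the $\epsilon$ of the other and summing over
$h,\bar h\in\{0,1\}$, we get
\begin{equation}\label{face}
\begin{aligned}
\text{I:}\quad&\epsilon(E)E+\epsilon(F)F+EF+\epsilon(FE),\\
\text{II:}\quad&\epsilon(E)E+\epsilon(F)F+FE+\epsilon(EF).
\end{aligned}
\end{equation}
A choice of $h,\bar h$ is forbidden exactly when a label in one of the two webs
leaves its range, and the corresponding terms then vanish. By (iii) the two
expressions are equal, for each choice of the outgoing links.

A boundary face has two external edges, one of which is a leg, and its states are
determined by its links. By (i), its web has the following form in both patterns.
\begin{itemize}
\item On the left or right side, the leg merges with the incoming link to form the
outgoing link.
\item On the top side or in a top corner, the leg continues as the link labelled
$1$.
\item On the bottom side or in a bottom corner, the leg is the reversed link
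labelled $d-1$.
\end{itemize}
So the contributions agree, except that the leg has moved to the other external
edge of the face.

Thus $\Psi_+$ becomes $\Psi_-$ when each leg is moved in this way, and this remains
true with the labels of any of the links prescribed. The two classes of faces move
the legs in opposite directions. Therefore $\Psi_+$ and $\Psi_-$ are one vector
$\Psi$, and $\rho\Psi=\Psi$.

\medskip\noindent{\it Refinement by the top row.}
Number the external edges at the top $1,\dots,m$, and give the left and right ends
of the top row the numbers $0$ and $m+1$. Restrict the sums $\Psi_\pm$ to the
matrices whose top row has its $1$ in column $r$. We obtain two vectors.
\begin{itemize}
\item $\Phi_r$ comes from the pattern in which vertex $(1,r)$ is a split. We number
the legs so that edge $r$ is leg $1$.
\item $\Xi_r$ comes from the other pattern. We number the legs so that edges $r-1$
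and $r+1$ are legs $1$ and $2$.
\end{itemize}
In $\Xi_r$, legs $1$ and $2$ merge at vertex $(1,r)$ into an edge labelled $2$. By
(ii), $e_1\Xi_r=[2]\Xi_r$.

For $1\le r<m$, choose the class containing the face between rows $1,2$ and columns
$r,r+1$. Its incoming links are $a=b=1$ exactly when the $1$ of the top row is in
column $r$ (then $h=0$) or in column $r+1$ (then $h=1$). These two links continue
the legs of the two boundary faces above them. Call these legs $1$ and $2$. With
$a=b=1$ prescribed, gyration gives
\[
\Phi_r+\Xi_{r+1}=\Xi_r+\rho\Phi_{r+1}.
\]
The terms of \eqref{face} with $h=0$ are $\epsilon(E)E+[2]$ in case I and
$\epsilon(E)E+e_1$ in case II. All other faces contribute equally in the two
patterns. Hence
\[
\Gamma_r=\Phi_r-\Xi_r
\]
lies in the image of $[2]-e_1$, and so $e_1\Gamma_r=0$.

The same argument applies to the two side faces between rows $1$ and $2$. The
incoming link of the left one is $1$ exactly when the top $1$ is in the first
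column, and that of the right one is $1$ exactly when it is in the last column.
This gives $\rho\Phi_1=\Xi_1$ and $\Phi_m=\Xi_m$. With $\Gamma_0=\Gamma_m=0$, we
have therefore shown that for $1\le r\le m$
\begin{equation}\label{chain}
\Phi_r=\Xi_r+\Gamma_r,\qquad \rho\Phi_r=\Xi_r+\Gamma_{r-1},\qquad
([2]-e_1)\Phi_r=[2]\Gamma_r .
\end{equation}
For $\Phi(t)=\sum_rt^{r-1}\Phi_r$ these relations give
\begin{equation}\label{scatter}
\rho\,\Phi(t)=\Big(t+(1-t)\frac{e_1}{[2]}\Big)\Phi(t).
\end{equation}
In particular $\rho\Phi(1)=\Phi(1)$.

Put $\Sym=1+\rho+\dots+\rho^{L-1}$. The first two relations in \eqref{chain} give
$\Sym\Gamma_r=\Sym\Gamma_{r-1}$, so $\Sym\Gamma_r=0$ for all $r$. Thus
$\Sym\Phi_r=\Sym\Xi_r$. Since $\Psi$ is the sum over $r$ of a rotation of either
$\Phi_r$ or $\Xi_r$, we get $\Sym\Psi=\Sym\Phi(1)$. Both vectors are invariant
under $\rho$, so $\Psi=\Phi(1)$. Finally, by the third relation in \eqref{chain},
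\[
\sum_{i=1}^L([2]-e_i)\Psi=\Sym\,([2]-e_1)\Phi(1)=[2]\sum_r\Sym\Gamma_r=0 .
\]
By \eqref{twowebs} and Theorem~3, $\epsilon(\Psi)$ is positive, so $\Psi\ne0$. This
proves our last result.

\begin{theorem}
For all $d\ge2$ and $m\ge2$, at $q=e^{i\pi/(d+1)}$, the vector
\[
\Psi=\sum_{B\in\mathcal A}\wt(B)\,\frac{W_+(B)}{\epsilon(W_+(B))}
\]
is nonzero, is invariant under rotation, and solves the ground state equation
\eqref{ground}. It satisfies $\epsilon(\Psi)=([d]!)^{m^2}A_m^{(d)}$. Its refinement
$\Phi(t)$ by the position of the $1$ in the top row solves the scattering equation
\eqref{scatter}.
\end{theorem}

For $d=2$ this is the theorem of Cantini and Sportiello, together with their
one-parameter refinement. For $d>2$ the weights are algebraic numbers, and we do
not obtain an unweighted set counted by $A_m^{(d)}$. The correspondence is proved
here only for rows of spin $1/2$; we leave open whether it extends to the other
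symmetric cases of Theorem~2.

\end{document}
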